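\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\ck}{\mathcal{K}}
\numberwithin{equation}{section}

\begin{document}
\title[The string spectrum at large $N$]{The closed string spectrum of large $N$ lattice gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Large $N$ gauge theories are expected to be theories of free closed strings, with infinitely many stable particles whose number grows exponentially with the energy. This article proves these predictions for $SO(N)$ lattice gauge theory at strong coupling, in any dimension $d\ge3$. As $N\to\infty$, the energy levels converge to those of a gas of free bosons with one species for each closed string on the lattice. The energy of every species is the length of its string times $\log(1/\beta)+O(1)$. In infinite volume, the limiting two-point functions are sums of one-particle terms, with no continuum. The exponential lower bound on the number of states is proved at every coupling.
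\end{abstract}
\maketitle

\section{Introduction}

Wilson \cite{wilson} introduced lattice gauge theories as discrete models of quantum Yang--Mills fields. Such a theory has a Hamiltonian, and the particles described by this Hamiltonian are called glueballs. The mass gap problem concerns the lightest of them. This paper is about all of them, in the limit where the gauge group is large.

We begin with the model. Let $d\ge3$ and let $\Lambda\subset\zz^d$ be a finite box. A configuration $Q$ attaches a matrix $Q_e\in SO(N)$ to each directed nearest-neighbor edge $e$ of $\Lamb$, subject to $Q_{e^{-1}}=Q_e^{-1}$. For a path $w=e_1\cdots e_n$ put $Q_w:=Q_{e_1}\cdots Q_{e_n}$. If $w$ is closed, $W_w:=\Tr Q_w$ is its Wilson loop variable. For $\beta>0$, the theory is the probability measure
\[
Z^{-1}\exp\Bigl(N\beta\sum_p W_p\Bigr)\prod_e dQ_e ,
\]
where $p$ runs over the unit squares (plaquettes) of $\Lambda$, each undirected edge and each square is counted once, and $dQ_e$ is Haar measure. Expectations are written $\avg{\cdot}$. Strong coupling means that $\beta$ is small.

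The limit $N\to\infty$ at fixed $\beta$ is due to 't Hooft \cite{thooft}, who argued that it turns the gauge theory into a string theory. In terms of particles, this makes three predictions.
\begin{enumerate}
\item The glueballs become stable and do not interact, and there are infinitely many species (Witten \cite{witten}; see also \cite{yaffe}).
\item They are the states of a closed string, whose energy is its length times a tension (see \cite{kss} for the lattice picture).
\item The number of species with energy at most $E$ grows exponentially in $E$. This is Hagedorn's law \cite{hagedorn}, and it gives the theory a limiting temperature (Thorn \cite{thorn}).
\end{enumerate}
The third prediction has been derived by physicists in weakly coupled theories on a sphere \cite{sundborg,ammpv}. Cohen \cite{cohen} gave a heuristic argument for it in QCD.

The rigorous literature approaches the subject from two sides. For fixed $N$ and small $\beta$, L\"uscher \cite{luscher} constructed the Hamiltonian, Osterwalder and Seiler \cite{os} proved that it has a mass gap, and Schor \cite{schor} isolated the lightest glueballs. For large $N$, Chatterjee \cite{chatterjee} expressed the limit of Wilson loop expectations at strong coupling as a sum over string trajectories, and Chatterjee and Jafarov \cite{cj} did the same for the terms of the $1/N$ expansion. Surface representations were then developed in \cite{cps,bcs,lemoine1,lemoine2}. A mass gap and the area law in a range of $\beta$ that does not shrink with $N$ were obtained in \cite{szz,nissim,cns}. In these works the strings are a device for computing expectations. As far as we know, none of the three predictions has been proved for a lattice gauge theory.

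The purpose of this paper is to prove all three at strong coupling, and to prove the lower bound in the third at every coupling. The main estimate says that the $j$th lightest glueball has energy
\[
E_j=n_j\bigl(\log(1/\beta)+O(1)\bigr),
\]
where $n_j$ is the length of the $j$th shortest closed string and the error is uniform in $j$. The uniformity is what gives Hagedorn's law. It is not a matter of ordinary perturbation theory, since for fixed $\beta$ the perturbation of a long string is large.

The two directions of the estimate have different proofs. To bound $E_j$ from above, we write the transfer matrix as an inner product of coherent states. Wilson loops then act by creation operators, whose norms can be estimated by counting planar pairings. This works for all $\beta$. To bound $E_j$ from below, we solve the linearized Makeenko--Migdal equations \cite{mm} in a half-space, and find that one step in time damps a string of length $n$ by a factor $(C\beta)^n$. A last argument shows that no other state keeps a finite energy as $N\to\infty$.

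Several ideas are borrowed. Counting states with exponentially many loop operators is the strategy of \cite{cohen}. The linearized loop equation and its use for central limit theorems come from the work of Guionnet with Maurel-Segala and Novak \cite{gms,gn}. The degree-lowering operators in Section \ref{sec:var} are modeled on those of Mai, Speicher and Weber \cite{msw}, which rest on Voiculescu's conjugate variables. Obtaining a discrete spectrum from an operator that improves an exponential weight is familiar from Ruelle \cite{ruelle}.

Section \ref{sec:defs} contains the definitions, and the results are stated in Section \ref{sec:results}.

\section{Closed strings and energy levels}\label{sec:defs}

Write points of $\zz^d$ as $(x,t)$, with $x\in\zz^{d-1}$, and call $t$ the time. Space is a set $\Sigma$, which is either $\zz^{d-1}$ or a finite box in $\zz^{d-1}$ with at least three points on each side. Distances are measured in the maximum norm.

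A path is reduced if no edge in it is followed by its inverse. A loop is a nonempty closed path all of whose cyclic shifts are reduced, considered up to cyclic shift and reversal. Erasing backtracks from a closed path $w$ leaves a loop or the empty path; call the result $[w]$. The length of a loop $l$ is $|l|$, and we put
\[
X_l:=W_l-\avg{W_l}.
\]
For a finite linear combination of loops $P=\sum c_l\,l$, let $W_P:=\sum c_lW_l$, $X_P:=\sum c_lX_l$ and $\|P\|^2:=\sum|c_l|^2$.

A \emph{closed string} is a loop in $\Sigma\times\{0\}$. If $\Sigma$ is finite, let $n_1\le n_2\le\cdots$ be the lengths of all closed strings. If $\Sigma=\zz^{d-1}$, let $n_1\le n_2\le\cdots$ be the lengths of their translation classes. In the latter case, for $d=4$, the list starts with three $4$'s and twenty-two $6$'s.

Now let $\Sigma$ be finite. For configurations $U,V$ on $\Sigma$, let $S(U):=N\beta\sum_{p\subset\Sigma}\Tr U_p$ and
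\[
I(U,V):=\int\exp\Bigl(N\beta\sum_{e=(x,y)}\Tr(U_eg_yV_e^Tg_x^T)\Bigr)\prod_{x\in\Sigma}dg_x ,
\]
where $g_x\in SO(N)$. A function of $U$ is gauge invariant if it is unchanged by $U_{(x,y)}\mapsto g_xU_{(x,y)}g_y^T$. The transfer matrix $\mathbb T$ is the operator with kernel $e^{S(U)/2}I(U,V)e^{S(V)/2}$ on square integrable gauge invariant functions. It is compact and positive definite \cite{luscher}. By the Perron--Frobenius theorem its top eigenvalue is simple, with a positive normalized eigenfunction $\psi$. The Hamiltonian is
\[
H_N:=-\log(\mathbb T/\|\mathbb T\|),
\]
and its eigenvalues, repeated according to multiplicity, are denoted by
\[
0=\ce_0(N)<\ce_1(N)\le\ce_2(N)\le\cdots .
\]
As the time extent of the box tends to infinity in both directions, the time slices converge to a stationary Markov chain. Its invariant law is $\psi^2dU$, and its transition operator $\ck:=\psi^{-1}e^{-H_N}\psi$ has eigenvalues $e^{-\ce_i(N)}$.

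\section{Main results: The string spectrum}\label{sec:results}

The first theorem has no restriction on the coupling.

\begin{thm}\label{every}
For each $\beta>0$ there is a constant $\kappa$, depending only on $d$ and $\beta$, such that for any finite box $\Sigma$ and any $j\ge1$,
\[
\ce_j(N)\le\kappa n_j\quad\text{for all sufficiently large }N.
\]
In particular, for every $m\ge 1$ and all large $N$ there are at least $2^m/m$ levels in $(0,4\kappa m]$, and $\Tr e^{-H_N/\theta}\to\infty$ as $N\to\infty$ whenever $\theta>4\kappa/\log2$.
\end{thm}

For fixed $N$ the trace is finite at every temperature $\theta$, because $\mathbb T$ has a smooth kernel. The limiting temperature is thus a large $N$ phenomenon. The second theorem identifies the whole spectrum at strong coupling.

\begin{thm}\label{box}
There are positive constants $\beta_0$ and $C_0<\log(1/\beta_0)$, depending only on $d$, with the following property. For $0<\beta\le\beta_0$ and any finite box $\Sigma$, there is a sequence $0<E_1\le E_2\le\cdots$ such that:
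\begin{enumerate}
\item[\textup{(i)}] For every $j$, $|E_j-n_j\log(1/\beta)|\le C_0n_j$.
\item[\textup{(ii)}] List the numbers $\sum_jm_jE_j$ in increasing order with multiplicity, starting from index zero, where $(m_j)$ runs over finitely supported sequences of nonnegative integers. Then for each $i$, $\ce_i(N)$ converges to the $i$th term of this list as $N\to\infty$.
\end{enumerate}
\end{thm}

The list in (ii) is the spectrum of free bosons with one-particle energies $E_j$. The third theorem is the version in infinite volume, where particles carry a momentum.

\begin{thm}\label{infinite}
Let $\Sigma=\zz^{d-1}$ and $0<\beta\le\beta_0$, and let $\Lambda_N$ be any boxes increasing to $\zz^d$.
\begin{enumerate}
\item[\textup{(i)}] As $N\to\infty$, the variables $X_l$ converge jointly in law to a centered Gaussian family. Its covariance $G$ does not depend on the boxes and decays exponentially.
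\item[\textup{(ii)}] For each $k\in[-\pi,\pi]^{d-1}$ there is a Hilbert space $\ch(k)$, densely spanned by vectors indexed by the closed strings, and a compact positive definite operator $T(k)$ on it, such that for all closed strings $\gamma,\gamma'$ and $t\in\zz$,
\[
\sum_{x}e^{ik\cdot x}G(\gamma,\gamma'+(x,t))=(\gamma,T(k)^{|t|}\gamma').
\]
\item[\textup{(iii)}] The eigenvalues $e^{-E_1(k)}\ge e^{-E_2(k)}\ge\cdots$ of $T(k)$ are continuous in $k$, and
\[
|E_j(k)-n_j\log(1/\beta)|\le C_0n_j\quad\text{for all $j$ and $k$}.
\]
\item[\textup{(iv)}] For each $k$, as $E\to\infty$, all limit points of $E^{-1}\log\#\{j:E_j(k)\le E\}$ lie between
\[
\frac{\log(2d-3)}{\log(1/\beta)+C_0}\quad\text{and}\quad\frac{\log(2d-3)}{\log(1/\beta)-C_0}.
\]
\end{enumerate}
\end{thm}

By (ii), a two-point function at fixed momentum is a sum of terms $z_je^{-|t|E_j(k)}$. There is no continuous spectrum at any energy. So every glueball is stable in the limit, including those that are heavy enough to decay into lighter ones. Loops that extend in time produce no further states, by Theorem \ref{gauss}(iii) below.

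We do not prove discreteness of the spectrum beyond strong coupling, nor that the ratio in (iv) converges. Nothing is claimed about the continuum limit.

\section{Preliminary lemmas}

From now on $C$ and $c$ denote positive constants that depend only on $d$ and $\max\{1,\beta\}$, and may change from line to line. Constants with a subscript may depend on the subscript as well.

Fix a directed edge $e$. Let $A^{ij}$ be the difference of the $(i,j)$ and $(j,i)$ matrix units, and let $\partial_{ij}$ be the derivative at $s=0$ along $Q_e\mapsto\exp(sA^{ij})Q_e$. Each occurrence of $e$ or $e^{-1}$ in a loop $l$ gives one way of reading $l$, forward or backward, as a closed path $l_*$ beginning with $e$. For a closed path $w$ based at the initial vertex of $e$, put
\begin{align*}
J_e(w,l)&:=\sum_{l_*}(W_{w^{-1}l_*}-W_{wl_*}),\\
\mathcal S_e(w)&:=\sum_{w=aeb}(W_aW_{eb}-W_{a^{-1}eb})-\sum_{w=ae^{-1}b}(W_{ae^{-1}}W_b-W_{ea^{-1}b}).
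\end{align*}
The products of two traces in $\mathcal S_e(w)$ are called splittings, and the single traces are called twistings. The following is the master loop equation of \cite{chatterjee}, in a single-location form as in \cite{cps}.

\begin{lmm}\label{loop}
We have $\sum_{i,j}(Q_w)_{ji}\partial_{ij}W_l=J_e(w,l)$, and for any smooth $F$,
\[
\avg{F\,\mathcal S_e(w)}=N\beta\sum_p\avg{F\,J_e(w,p)}+\sum_{i,j}\avg{(Q_w)_{ji}\partial_{ij}F}.
\]
This remains true after conditioning on any edges other than $e$. It also remains true if fixed matrices are inserted into $w$, with inversion read as transposition.
\end{lmm}
\begin{proof}
For any matrices $M,M'$,
\begin{align*}
\sum_{i,j}(MA^{ij}M')_{ji}&=\Tr(M^TM')-\Tr M\Tr M',\\
\sum_{i,j}M_{ji}\Tr(A^{ij}M')&=\Tr(M^TM')-\Tr(MM').
\end{align*}
The second identity gives the first claim. The first identity gives $\sum_{i,j}\partial_{ij}(Q_w)_{ji}=-\mathcal S_e(w)$. Now apply $\partial_{ij}$ to $(Q_w)_{ji}F\exp(N\beta\sum_pW_p)$, sum over $i,j$, and integrate over $Q_e$. The result is zero by invariance of Haar measure.
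\end{proof}

Give $SO(N)$ the Hilbert--Schmidt metric. Its Ricci curvature is $(N-2)/4$. Differentiating along geodesics, we see that
\begin{equation}\label{derivs}
|\nabla W_l|^2\le N|l|^2,\qquad \|\Hess W_l\|_{\mathrm{op}}\le|l|^2,
\end{equation}
and that the Hessian of $N\beta\sum_pW_p$ has norm at most $8(d-1)N\beta$. The next lemma is the observation of Shen, Zhu and Zhu \cite{szz}.

\begin{lmm}\label{conc}
Let $\beta\le1/(128d)$ and $N\ge4$. After conditioning on any set of edges,
\[
\operatorname{Ent}(F^2)\le\frac{32}N\avg{|\nabla F|^2},\quad
\operatorname{Var}(F)\le\frac{16}N\avg{|\nabla F|^2},\quad
\avg{e^{F-\avg F}}\le e^{8\|\nabla F\|_\infty^2/N}.
\]
In particular, $\avg{|X_l|^r}^{1/r}\le C_r|l|$ for all $r\ge1$.
\end{lmm}
\begin{proof}
The Bakry--\'Emery curvature is at least $(N-2)/4-8dN\beta\ge N/16$. The three inequalities are the standard consequences \cite[Chapters 4 and 5]{bgl}. The last claim follows from \eqref{derivs}.
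\end{proof}

There are at most $(2d)^n$ loops of length $n$ through a given vertex, and at most $(2d)^n$ loops of length $\le n$ through a given edge. We also need lower bounds.

\begin{lmm}\label{count}
A finite box $\Sigma$ contains at least $2^m/m$ closed strings of length $\le4m$. In $\zz^{d-1}$, the number of translation classes of closed strings of length $\le n$ is $(2d-3)^{n+O(\log n)}$.
\end{lmm}
\begin{proof}
Two adjacent plaquettes freely generate the fundamental group of their union. So words of length $m$ in these two generators, without inverses, give different loops unless they are cyclic shifts of each other. This proves the first claim.

In the second claim the upper bound is clear. Consider reduced paths of length $m$ from the origin that have a prescribed first step and a different last step. There are at least $(2d-3)^{m-2}$ of them, and a fraction at least $(2m+1)^{-d}$ of them have the same endpoint. Follow one of these by the negated steps of another. The result is a loop of length $2m$, and each translation class is obtained at most $4m$ times.
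\end{proof}

\section{Nondegeneracy of Wilson loop variables}\label{sec:var}

Here we show that different loops are linearly independent, in a quantitative sense, at every coupling.

\begin{thm}\label{gram}
For each $n$ there is $N_0=N_0(d,\beta,n)$ such that the following holds for $N\ge N_0$ and every box $\Lambda$. If $P$ is a linear combination of loops of length $\le n$, then
\[
\avg{|X_P|^2}\ge c^n\|P\|^2.
\]
\end{thm}

We first prove the analogue for open paths. The maps $w\mapsto Q_w$ and $w\mapsto\tr(w):=N^{-1}W_w$ are extended linearly, with $\tr(w):=0$ if $w$ is not closed.

\begin{lmm}\label{open}
Let $Y=\sum y_w\,w$ be a real linear combination of reduced paths of length $\le n$ from a vertex $v$ to a vertex $v'$. For $N\ge N_0(d,\beta,n)$,
\[
\avg{N^{-1}\Tr Q_YQ_Y^T}\ge c^n\max_wy_w^2 .
\]
\end{lmm}
\begin{proof}
Let $\xi_e:=\beta\sum_p(p^{-1}-p)$, where $p$ runs over the plaquettes through $e$, read so as to begin with $e$. For a closed path $w$ based at the initial vertex of $e$, define
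\[
\epsilon_e(w):=\sum_{w=aeb}\tr(a)\tr(eb)-\sum_{w=ae^{-1}b}\tr(ae^{-1})\tr(b)-\tr(w\xi_e).
\]
Apply Lemma \ref{loop} with $F=\epsilon_e(w)$ and divide by $N^2$. Since $F$ is a polynomial in normalized traces, the twistings contribute $O(N^{-1})$ and the last term contributes $O(N^{-2})$. Thus
\begin{equation}\label{defect}
\avg{\epsilon_e(w)^2}\le C_{|w|}/N .
\end{equation}

Now fix the configuration. For a reduced path $w$ that starts at the initial vertex of $e$, put
\[
D_ew:=\sum_{w=aeb}\tr(a)\,b-\sum_{w=ae^{-1}b}\tr(ae^{-1})\,e^{-1}b .
\]
This is a combination of proper final segments of $w$, with coefficients in $[-1,1]$. If $ew'$ is reduced, the coefficient of $w'$ in $D_eY$ is
\[
y_{ew'}+\sum_{|a|\ge3}\vartheta_a\,y_{aw'},\qquad|\vartheta_a|\le1 .
\]
Let $A:=16d^2$ and $\|Y\|_*:=\max_wA^{|w|}|y_w|$. Since $A\sum_{r\ge3}(2d/A)^r\le1/4$, we get
\[
A^{|ew'|}|y_{ew'}|\le A\|D_eY\|_*+\tfrac14\|Y\|_*.
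\]
Similarly, the coefficient of the empty path is at most $|\tr Y|+\frac14\|Y\|_*$ in absolute value. Hence $\|Y\|_*\le2|\tr Y|+2A\max_e\|D_eY\|_*$. Each $D_e$ lowers the length, so iteration gives
\begin{equation}\label{extract}
\|Y\|_*\le2\sum_{r=0}^n(2A)^r\max|\tr(D_{e_r}\cdots D_{e_1}Y)| ,
\end{equation}
where the maximum is over paths $e_1\cdots e_r$ from $v$ to $v'$.

Next we move the operators $D_e$ off $Y$. For a path $u$ that ends at the final vertex of $e$, put
\[
D_e^*u:=ue^{-1}\xi_e-\sum_{ue^{-1}=aeb}\tr(eb)\,a+\sum_{ue^{-1}=ae^{-1}b}\tr(b)\,ae^{-1}.
\]
In the definition of $\epsilon_e(wue^{-1})$, separate the occurrences of $e^{\pm1}$ inside $w$ from the others. This gives
\[
\tr((D_ew)u)=\tr(w\,D_e^*u)+\epsilon_e(wue^{-1})
\]
whenever $wue^{-1}$ is a closed path. The operator $D_e^*$ increases lengths by at most five. It has norm at most $C$ in the $\ell^1$ norm with weight $2^{|u|}$, because the two sums consist of initial segments of $ue^{-1}$, each appearing at most twice. Also $|\tr(Yu)|\le(N^{-1}\Tr Q_YQ_Y^T)^{1/2}$ for any path $u$.

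Starting from the empty path $u$ and applying this $r$ times, we deduce from \eqref{extract} that
\[
\|Y\|_*\le C^n(N^{-1}\Tr Q_YQ_Y^T)^{1/2}+C_n\|Y\|_*\max|\epsilon_e(w)| ,
\]
where the maximum is over at most $C_n$ pairs $(e,w)$ with $|w|\le7n$. Take $L^2$ norms. By \eqref{defect}, the last term can be absorbed into the left side when $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gram}]
By taking real and imaginary parts, we may assume that $P=\sum c_l\,l$ is real. For an edge $e$ let $Y_e:=\sum_lc_l\sum_{l_*}(l_*-l_*^{-1})$. The gradient of $W_P$ in the variable $Q_e$ has squared norm $\frac14\Tr Q_{Y_e}Q_{Y_e}^T$. The paths $l_*$ begin with $e$ and the paths $l_*^{-1}$ do not. So the coefficient of $l_*$ in $Y_e$ is a positive integer multiple of $c_l$. Lemma \ref{open} now gives
\[
\avg{|\nabla W_P|^2}\ge c^nN\sum_e\max_{l\ni e}c_l^2\ge c^nN\|P\|^2 .
\]
Let $S_\Lambda:=N\beta\sum_pW_p$ and $L:=\Delta+\nabla S_\Lambda\cdot\nabla$. Bochner's identity says that
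\[
\avg{(LW_P)^2}=\avg{\|\Hess W_P\|_{\mathrm{HS}}^2+(\operatorname{Ric}-\Hess S_\Lambda)(\nabla W_P,\nabla W_P)} .
\]
By \eqref{derivs}, $\|\Hess W_l\|_{\mathrm{HS}}^2\le|l|^5N^2$. Loops with no common edge have orthogonal gradients and orthogonal Hessians, and each loop in $P$ shares an edge with at most $n(2d)^n$ others. Therefore $\avg{(LW_P)^2}\le C^nN^2\|P\|^2$. Finally,
\[
\avg{|\nabla W_P|^2}^2=\avg{X_P\,LW_P}^2\le\avg{X_P^2}\avg{(LW_P)^2},
\]
and the theorem follows.
\end{proof}

\section{The Hagedorn bound at every coupling}

In this section $\Sigma$ is finite and $\Lambda=\Sigma\times\{1-M,\dots,M\}$. Let $U$ and $V$ be the restrictions of $Q$ to times $0$ and $1$. For a linear combination $P$ of closed strings, regard $X_P$ as a function of one time slice, and put
\[
\Phi(P):=\avg{\overline{X_P(U)}\,X_P(V)} .
\]

\begin{thm}\label{creation}
Let $P$ and $P'$ be linear combinations of closed strings, where those in $P$ have length $\le n$. If $N\ge N_0(d,\beta,n)$, then
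\begin{equation}\label{cs}
|\avg{\overline{X_P}X_{P'}}|^2\le\Phi(P')\bigl(\Phi(P)+(C/\beta)^n\|P\|^2\bigr).
\end{equation}
Moreover, $\Phi(P)\ge(c\beta)^n\avg{|X_P|^2}$.
\end{thm}
\begin{proof}
Integrate out the edges below time $0$ and above time $1$, and remove the edges between the two slices by a gauge transformation of $V$. By reflection symmetry there is a finite positive measure $\nu$ such that, for gauge invariant $F$ and $F'$,
\[
\avg{F(U)F'(V)}=\iint F(U)F'(V)e^{s^2U\cdot V}\nu(dU)\nu(dV),
\]
where $s^2=N\beta$ and $U\cdot V=\sum_e\Tr U_eV_e^T$.

Take a bosonic Fock space with one annihilation operator for each matrix entry of $U$, and denote this family of operators by $\mathbf a$. Let $\varepsilon(U)$ be the coherent vectors with
\[
\mathbf a\,\varepsilon(U)=sU\varepsilon(U),\qquad(\varepsilon(U),\varepsilon(V))=e^{s^2U\cdot V}.
\]
Put $\Psi_F:=\int F(U)\varepsilon(U)\nu(dU)$. Then $\|\Psi_{X_{P'}}\|^2=\Phi(P')$; in particular $\Phi\ge0$. View $X:=\overline{X_P}$ as a polynomial in the matrix entries, using transposes for reversed edges. Since $X(\mathbf a/s)\Psi_F=\Psi_{XF}$,
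\[
|\avg{XX_{P'}}|^2=|(X(\mathbf a/s)^*\Psi_1,\Psi_{X_{P'}})|^2\le\Phi(P')\,\|X(\mathbf a/s)^*\Psi_1\|^2 .
\]
By normal ordering,
\[
\|X(\mathbf a/s)^*\Psi_1\|^2=\sum_{r=0}^n\frac{(N\beta)^{-r}}{r!}\iint\partial^r\overline X(U)\cdot\partial^rX(V)\,e^{s^2U\cdot V}\nu(dU)\nu(dV).
\]
The term $r=0$ is $\Phi(P)$. We bound the other integrands pointwise.

For two strings $\gamma,\gamma'$, the quantity $\partial^rW_\gamma(U)\cdot\partial^rW_{\gamma'}(V)/r!$ is a sum over matchings of $r$ positions of $\gamma$ with $r$ positions of $\gamma'$ carrying the same undirected edges. Deleting the matched letters cuts each string into $r$ arcs, and the contraction of indices joins every end of an arc of $\gamma$ to an end of an arc of $\gamma'$. The arcs form cycles, each of which contributes the trace of an orthogonal matrix.

A cycle contains at least two arcs, so there are at most $r$ cycles. If there are exactly $r$, consecutive positions are matched to consecutive positions. The matching is then determined by the two sets of positions and by the partner of one position. So there are at most $n4^n$ such matchings in all, and each contributes at most $\beta^{-r}$ after division by $(N\beta)^r$. Every other matching contributes at most $\beta^{-r}/N$.

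Thus for large $N$, the terms with $r\ge1$ coming from $\gamma,\gamma'$ add up to at most $(C/\beta)^n$. They vanish unless $\gamma$ and $\gamma'$ share an edge. Summing over $\gamma,\gamma'$ proves \eqref{cs}.

Now take $P'=P$ and write $v:=\avg{|X_P|^2}$. We have $\Phi(P)\le v$, and $\|P\|^2\le C^nv$ by Theorem \ref{gram}. So \eqref{cs} gives $v^2\le\Phi(P)(C/\beta)^nv$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{every}]
Let $n=n_j$ and $N\ge N_0$, and send $M\to\infty$. By Theorem \ref{gram}, the functions $X_P$, with $P$ a combination of strings of length $\le n$, form a space of dimension at least $j$ in $L^2(\psi^2dU)$. This space is orthogonal to the constants. On it, $(X_P,\ck X_P)\ge(c\beta)^n(X_P,X_P)$ by Theorem \ref{creation}. The min-max principle gives $e^{-\ce_j(N)}\ge(c\beta)^{n_j}$. The remaining claims follow from Lemma \ref{count}.
\end{proof}

\section{The linearized master loop equation}

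For the rest of the paper, let
\[
R:=10d,\qquad\rho:=(48dR^4\beta)^{-1},
\]
and assume that $\beta$ is so small that $\rho\ge16d^2R$. Then Lemma \ref{conc} applies. The space $\Sigma$ may be finite or infinite, loops lie in $\Sigma\times\zz$, and $\Lambda_N$ is any sequence of boxes increasing to $\Sigma\times\zz$.

\begin{thm}\label{gauss}
\begin{enumerate}
\item[\textup{(i)}] The variables $X_l$ converge jointly, in law and in moments, to a centered Gaussian family whose covariance $G$ does not depend on the boxes.
\item[\textup{(ii)}] For all loops, $|G(l,l')|\le R^{|l|+|l'|}e^{-\dist(l,l')}$.
\item[\textup{(iii)}] For each loop $l$ in $\{t\ge0\}$ there are real numbers $a(l,\gamma)$, indexed by closed strings, such that
\[
G(l,l')=\sum_\gamma a(l,\gamma)G(\gamma,l')\quad\text{for every loop $l'$ in }\{t\le0\}.
\]
If $l=\gamma_0+(0,1)$ for a closed string $\gamma_0$, then
\begin{equation}\label{smooth}
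|a(l,\gamma)|\le R^{|\gamma_0|}\rho^{-|\gamma|}e^{-\dist(\gamma_0,\gamma)} .
\end{equation}
\end{enumerate}
\end{thm}

By (i), $G$ is invariant under the symmetries of $\Sigma\times\zz$. The proof uses one contraction estimate in two settings. In the \emph{full} setting, all edges are called active. In the \emph{half} setting, loops lie in $\{t\ge0\}$, and all edges are active except those in $\{t=0\}$.

Let $\tau_1,\tau_2$ be functions on closed paths that are bounded by one. For each loop $l$ with an active edge, choose an occurrence $e$ of such an edge, read $l$ so that it begins there, and define
\[
\mathsf Ml:=-\sum_{\substack{l=aeb\\a\neq\emptyset}}\{a,eb\}+\sum_{l=ae^{-1}b}\{ae^{-1},b\}+\beta\sum_p\bigl([l^{-1}p]-[lp]\bigr).
\]
Here $\{w,w'\}:=\tau_1(w')[w]+\tau_2(w)[w']$, the plaquettes through $e$ are read so as to begin with $e$, and the empty loop is identified with the zero vector.

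Fix a finite set $O$ of vertices. Let $u(l)$ and $v(l)$ be the numbers of active and inactive edges of $l$, and let $r(l)$ be the largest distance from a vertex of $l$ to $O$. Let $\|\cdot\|_\omega$ be the $\ell^1$ norm with weight
\[
\omega(l):=R^{u(l)}\rho^{v(l)}e^{r(l)} .
\]

\begin{lmm}\label{contract}
In both settings, $\|\mathsf Ml\|_\omega\le\frac12\omega(l)$.
\end{lmm}
\begin{proof}
Erasing backtracks does not increase the weight. Number the other occurrences of $e^{\pm1}$ in $l$ from $1$ to $m-1$, and consider the splitting at the $i$th. The second piece has at least $i$ fewer active edges than $l$. The first piece has at least $m-i$ fewer; if it is $ae^{-1}$, this uses the cancellation of its first and last letters. So the splittings contribute at most $2\omega(l)/(R-1)\le\omega(l)/4$.

A plaquette through an active edge has at most one inactive edge, and in the half setting it lies in $\{t\ge0\}$. Attaching it increases $r$ by at most one. There are at most $4d$ such terms, so they contribute at most $12d\beta R^4\rho\,\omega(l)=\omega(l)/4$.
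\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
By Lemma \ref{conc}, every subsequence has a further subsequence along which all the numbers $\avg{W_l}/N$ and all joint moments of the $X_l$ converge. Let $\tau(l)$ be the limit of $\avg{W_l}/N$. Then $W_l/N\to\tau(l)$ in every $L^r$ with $r<\infty$. Lemma \ref{loop} with $F=1$ gives
\[
\tau(l)=-\sum_{\substack{l=aeb\\a\ne\emptyset}}\tau(a)\tau(eb)+\sum_{l=ae^{-1}b}\tau(ae^{-1})\tau(b)+\beta\sum_p\bigl(\tau(l^{-1}p)-\tau(lp)\bigr).
\]
If $\tau'$ is another such limit, then $\varphi=\tau-\tau'$ satisfies $\varphi(l)=\varphi(\mathsf Ml)$ in the full setting, with $(\tau_1,\tau_2)=(\tau,\tau')$. By Lemma \ref{contract}, $\varphi=0$. So $\tau$ is unique, as was first shown in \cite{chatterjee}. From now on $\tau_1=\tau_2=\tau$.

Let $F=X_{l_1}\cdots X_{l_q}$, and let $m(l)$ be the limit of $\avg{X_lF}$ along the subsequence. Apply Lemma \ref{loop} to $w=l$ and $F-\avg F$, and divide by $N$. The initial occurrence of $e$ contributes $(1-N^{-1})\avg{X_lF}$. The other twistings vanish in the limit. For a splitting,
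\[
N^{-1}\avg{W_wW_{w'}(F-\avg F)}\to\tau(w')m([w])+\tau(w)m([w']).
\]
Let $\chi(l,l'):=\lim J_e(l,l')/N$, where $e$ is the chosen edge of $l$. This is bounded by $2|l'|$ and vanishes unless $l'$ contains $e^{\pm1}$. We obtain
\begin{equation}\label{lin}
m(l)=m(\mathsf Ml)+\sum_{i=1}^q\chi(l,l_i)\lim\Bigl\langle\prod_{j\ne i}X_{l_j}\Bigr\rangle ,
\end{equation}
for any choice of the edge $e$. Since $|m(l)|\le C_F|l|$, Lemma \ref{contract} allows us to iterate this in the full setting. For $q=1$ the result is
\begin{equation}\label{cyl}
G(l,l')=\sum_{h\ge0}\chi(\mathsf M^hl,l').
\end{equation}
For general $q$ it is $m(l)=\sum_iG(l,l_i)\lim\avg{\prod_{j\ne i}X_{l_j}}$, which is the recursion for Gaussian moments. This proves (i).

Take $O$ to be the vertex set of $l$. A loop $l''$ that shares an edge with $l'$ has $r(l'')\ge\dist(l,l')$. So \eqref{cyl} gives $|G(l,l')|\le4|l'|R^{|l|}e^{-\dist(l,l')}$, which implies (ii).

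For (iii), work in the half setting. A loop $l'$ in $\{t\le0\}$ has no active edge, so \eqref{lin} reads $G(l,l')=G(\mathsf Ml,l')$. Iterate this identity, setting aside at each step the terms that are closed strings. By Lemma \ref{contract} the remainder tends to zero in $\|\cdot\|_\omega$, and the terms set aside add up to a series $\sum_\gamma a(l,\gamma)\gamma$ of norm at most $\omega(l)$. This proves the identity, since $|G(l'',l')|\le C|l''||l'|$. If $l=\gamma_0+(0,1)$ and $O$ is its vertex set, then $\omega(l)=R^{|\gamma_0|}$ and $\omega(\gamma)\ge\rho^{|\gamma|}e^{\dist(\gamma_0,\gamma)}$. This gives \eqref{smooth}.
\end{proof}

\section{The spectrum of one string}\label{sec:one}

If $\Sigma$ is finite, let $\mathcal L$ be the set of closed strings, and define matrices indexed by $\mathcal L$ by
\[
G_t(\gamma,\gamma'):=G(\gamma,\gamma'+(0,t)),\qquad T(\gamma',\gamma):=a(\gamma+(0,1),\gamma').
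\]
If $\Sigma=\zz^{d-1}$, fix a momentum $k$, let $\mathcal L$ contain one string from each translation class, and define
\begin{align*}
G_t(\gamma,\gamma')&:=\sum_xe^{ik\cdot x}G(\gamma,\gamma'+(x,t)),\\
T(\gamma',\gamma)&:=\sum_xe^{-ik\cdot x}a(\gamma+(0,1),\gamma'+(x,0)).
\end{align*}
In both cases the symmetries of $G$ show that $G_t$ is Hermitian and $G_{-t}=G_t$. Theorem \ref{gauss}(iii) shows that $G_{t+1}=G_tT$ for $t\ge0$. Put $(f,f'):=f^*G_0f'$ for finitely supported vectors $f,f'$, and let $\ch$ be the completion for this inner product.

\begin{thm}\label{one}
If $\beta$ is small enough, depending only on $d$, then $T$ defines a compact positive definite operator on $\ch$ of norm less than one. Its eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ satisfy
\[
(c\beta)^{n_j}\le\lambda_j\le(C\beta)^{n_j}\quad\text{for all }j .
\]
\end{thm}
\begin{proof}
Let $V_n$ be the finite-dimensional space of vectors supported on strings of length $\le n$, and let $\|\cdot\|_2$ be the $\ell^2$ norm. For $f\in V_n$ and finitely supported $f'$, we claim that
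\begin{gather}
(f,f)\ge c^n\|f\|_2^2,\qquad(f,Tf)\ge(c\beta)^n(f,f),\label{low}\\
|(f,f')|^2\le(f',Tf')\bigl((f,Tf)+(C/\beta)^n\|f\|_2^2\bigr).\label{inj}
\end{gather}
For finite $\Sigma$, let $N\to\infty$ in Theorems \ref{gram} and \ref{creation}. For infinite $\Sigma$, do the same for the combination
\[
\sum_{x\in B}\sum_{\gamma\in\mathcal L}e^{ik\cdot x}f_\gamma\,(\gamma+(x,0))
\]
and its analogue for $f'$. Then normalize by the volume of the cube $B$ and let $B$ increase to $\zz^{d-1}$, using Theorem \ref{gauss}(ii).

Let $K:=4dR$, and let $\cb$ be the space of vectors with
\[
\|f\|_\cb^2:=\sum_\gamma K^{2|\gamma|}|f_\gamma|^2<\infty .
\]
For any string $\gamma$, the sum of $e^{-\dist(\gamma,\gamma')}$ over all strings $\gamma'$ of length $r$ is at most $C|\gamma|(2d)^r$. So the matrix $(4d)^{-|\gamma|-|\gamma'|}e^{-\dist(\gamma,\gamma')}$ has row and column sums at most $C$, and the same holds after summing over translates. Let $T_{\ge n}$ denote $T$ followed by restriction to strings of length $\ge n$. Schur's test, Theorem \ref{gauss}(ii) and \eqref{smooth} give
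\begin{equation}\label{bbounds}
|(f,f')|\le C\|f\|_\cb\|f'\|_\cb,\qquad\|T_{\ge n}\|_{\cb\to\cb}\le C(4dK/\rho)^n\le(C\beta)^n .
\end{equation}

We use an observation of Lax \cite{lax}. If an operator $Z$ is bounded on $\cb$ and symmetric for $(\cdot,\cdot)$, then
\begin{equation}\label{lax}
\|Zf\|_\ch\le\|Z\|_{\cb\to\cb}\|f\|_\ch .
\end{equation}
Indeed, repeated use of the Cauchy--Schwarz inequality gives $\|Zf\|_\ch^q\le\|f\|_\ch^{q-1}\|Z^qf\|_\ch$ when $q$ is a power of two. Bound the last factor by $C\|Z\|_{\cb\to\cb}^q\|f\|_\cb$ and let $q\to\infty$.

Since $T=T_{\ge4}$ and $G_1$ is Hermitian, $T$ is a self-adjoint operator on $\ch$ of norm at most $(C\beta)^4<1$. It is nonnegative by \eqref{low}. The inequality \eqref{inj} extends to all $f'\in\ch$, and shows that $Tf'=0$ only if $f'=0$.

Let $P_n$ be the orthogonal projection of $\ch$ onto $V_{n-1}$, and let $\Pi_n:=1-P_n$. By \eqref{low} and \eqref{bbounds},
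\[
\|P_nf\|_\cb\le K^n\|P_nf\|_2\le C^n\|f\|_\ch\le C^n\|f\|_\cb .
\]
The range of $T-T_{\ge n}$ lies in $V_{n-1}$, so $\Pi_nT\Pi_n=\Pi_nT_{\ge n}\Pi_n$. This operator is symmetric, and so by \eqref{bbounds} and \eqref{lax},
\begin{equation}\label{tail}
\|\Pi_nT\Pi_n\|_{\ch\to\ch}\le(C\beta)^n .
\end{equation}
It differs from $T$ by an operator of finite rank. Hence $T$ is compact. If $n=n_j$, then $\dim V_{n-1}<j\le\dim V_n$. The min-max principle, with \eqref{tail} and \eqref{low}, gives the two bounds on $\lambda_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
Part (i) is contained in Theorem \ref{gauss}. For (ii), use $G_t=G_0T^{|t|}$, and represent a translate $\gamma+(x,0)$ of $\gamma\in\mathcal L$ by the vector $e^{-ik\cdot x}\gamma$. The estimate in (iii) is Theorem \ref{one}, and (iv) follows from it and Lemma \ref{count}.

It remains to prove continuity in $k$. Since $0\le T\le1$, \eqref{tail} gives $\|T-P_nTP_n\|\le2(C\beta)^{n/2}$ uniformly in $k$. The eigenvalues of $P_nTP_n$ solve a finite generalized eigenvalue problem for $G_1$ and $G_0$. These matrices are continuous in $k$, and $G_0$ is positive definite. So $\lambda_j$ is a uniform limit of continuous functions of $k$.
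\end{proof}

\section{Completeness of the string states}

We now finish the proof of Theorem \ref{box}. Let $\Sigma$ be finite and put $E_j:=-\log\lambda_j$. Part (i) is then Theorem \ref{one}. For part (ii) we must exclude states of bounded energy that cannot be built from Wilson loops of bounded length. We do so by showing that the transition law of the Markov chain is almost determined by the Wilson loops of its starting point. For configurations $U,\tilde U$ on $\Sigma$, put
\[
\delta(U,\tilde U):=\sup_\gamma R^{-|\gamma|}|W_\gamma(U)-W_\gamma(\tilde U)| .
\]

\begin{lmm}\label{equi}
Let $N\ge8$ and $\delta=\delta(U,\tilde U)$. For every real gauge invariant $f$,
\[
|\ck f(U)-\ck f(\tilde U)|^2\le\bigl(e^{C_\Sigma(\delta+1/N)^2}-1\bigr)\,\ck(f^2)(\tilde U).
\]
\end{lmm}
\begin{proof}
Let $\avg\cdot_{U,V}$ denote expectation in $\Sigma\times\{0,1\}$ given the two slices $U$ and $V$. Fix a vertex at time $1$ and a real matrix $B$ with $\Tr BB^T\le N$. Consider closed paths $l$ in this slab, with at most one insertion of $B$ or $B^T$ at the fixed vertex, and let $|l|$ be the number of edges. All of them satisfy $|W_l|\le N$ and $|\nabla W_l|^2\le N|l|^2$. Define
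\[
\varphi(l):=N^{-1}\bigl(\avg{W_l}_{U,V}-\avg{W_l}_{\tilde U,V}\bigr),\qquad\|\varphi\|:=\sup_lR^{-|l|}|\varphi(l)| .
\]

If $l$ stays at time $1$, then $\varphi(l)=0$. If it stays at time $0$, it has no insertion, and $R^{-|l|}|\varphi(l)|\le\delta/N$. If $|l|>N/8$, then $R^{-|l|}|\varphi(l)|\le CN^{-2}$. In the remaining case, apply Lemma \ref{loop} with $F=1$ at an edge of $l$ in the time direction, for both $U$ and $\tilde U$. Divide by $N^2$ and subtract. By Lemma \ref{conc}, replacing the expectation of each splitting by a product of expectations causes an error of at most $C|l|^2N^{-2}$. The splittings and plaquette terms are then estimated as in Lemma \ref{contract}. There are at most $|l|$ twistings, each of length $|l|$ and with a factor $1/N$. Hence
\[
(1-N^{-1})R^{-|l|}|\varphi(l)|\le\Bigl(\frac12+\frac{|l|}N\Bigr)\|\varphi\|+CN^{-2},
\]
and so $R^{-|l|}|\varphi(l)|\le\frac57\|\varphi\|+CN^{-2}$. Combining the cases,
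\begin{equation}\label{phi}
\|\varphi\|\le C(\delta/N+N^{-2}).
\end{equation}

Let $F(V):=\log I(U,V)-\log I(\tilde U,V)$. Let $A$ be an antisymmetric matrix of unit norm, and let $p$ be the plaquette in the time direction that begins with the edge $e$ at time $1$. The derivative of $F$ along $V_e\mapsto\exp(sA)V_e$ is
\[
N\beta\bigl(\avg{\Tr AQ_p}_{U,V}-\avg{\Tr AQ_p}_{\tilde U,V}\bigr).
\]
Taking $B=\sqrt NA$ in \eqref{phi}, we get $\|\nabla F\|_\infty^2\le C_\Sigma N(\delta+1/N)^2$.

The transition law from $U$ has density $e^F/\ck e^F(\tilde U)$ with respect to the transition law from $\tilde U$. The latter is a limit of marginals of conditioned measures in finite boxes, so Lemma \ref{conc} applies to it. By that lemma and Jensen's inequality, the second moment of the density is at most $\exp(32\|\nabla F\|_\infty^2/N)$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

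\begin{lmm}\label{ui}
Let $U$ have law $\psi^2dU$, and let $f$ be real and gauge invariant with $\mathbb Ef(U)^2\le1$. For any event $\mathcal A$ on the same probability space,
\[
\mathbb E\bigl[(\ck f(U))^2;\mathcal A\bigr]\le\frac{C}{\log(1+1/\mathbb P(\mathcal A))}.
\]
\end{lmm}
\begin{proof}
Take a unit tangent vector $(A_e)$ at $U$. The derivative of $\ck f$ in this direction is the conditional covariance, given $U$, of $f(V)$ and $N\beta\sum_e\Tr(A_eQ_{p_e})$. Here $p_e$ is the plaquette above $e$, read so as to begin with $e$. The second variable has squared gradient at most $CN^2$, so its conditional variance is at most $CN$ by Lemma \ref{conc}. Thus $|\nabla\ck f|^2\le CN\,\ck(f^2)$. The logarithmic Sobolev inequality gives $\operatorname{Ent}((\ck f)^2)\le C$. Now apply the entropy inequality
\[
\mathbb E[gh]\le\operatorname{Ent}(g)+\mathbb Eg\,\log\mathbb Ee^h
\]
with $g=(\ck f(U))^2$ and $h=\log(1+1/\mathbb P(\mathcal A))1_{\mathcal A}$.
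\end{proof}

\begin{proof}[Proof of Theorem \ref{box}\textup{(ii)}]
Divide $[-2^r,2^r]$ into intervals of length $2^{-r}$, and add the two remaining half-lines. Let $\mathcal F_r$ be the finite $\sigma$-algebra that records which of these sets contains $X_\gamma$, for each string with $|\gamma|\le r$. Let $\pi_r$ be the conditional expectation given $\mathcal F_r$.

Let $U$ and $\tilde U$ have law $\psi^2dU$ and be conditionally independent and identically distributed given $\mathcal F_r$. Then
\[
\mathbb E\,\delta(U,\tilde U)\le\sum_\gamma R^{-|\gamma|}\,\mathbb E|X_\gamma(U)-X_\gamma(\tilde U)| .
\]
By Lemma \ref{conc}, each term tends to zero as $r\to\infty$, uniformly in $N$, and is bounded by the summable quantity $C|\gamma|R^{-|\gamma|}$. So $\mathbb E\delta\le\eta_r^2$ for a sequence $\eta_r\to0$ that does not depend on $N$. For real $f$ of unit norm,
\[
\|(1-\pi_r)\ck f\|^2=\tfrac12\mathbb E|\ck f(U)-\ck f(\tilde U)|^2 .
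\]
Use Lemma \ref{equi} on the event $\{\delta\le\eta_r\}$, and Lemma \ref{ui} on its complement, which has probability at most $\eta_r$. Since $\ck$ is self-adjoint, we conclude that
\begin{equation}\label{unif}
\lim_{r\to\infty}\limsup_{N\to\infty}\|\ck-\pi_r\ck\pi_r\|=0 .
\end{equation}

Theorem \ref{gauss} applies to the stationary chain, because the time extent of $\Lambda_N$ may grow as fast as we like. So the variables $X_\gamma$ at times $0$ and $1$ converge to two copies of the Gaussian family over $\ch$, with cross-covariance $(\gamma,T\gamma')$. The conditional expectation operator $\ck_\infty$ of this Gaussian pair is the second quantization of $T$ \cite[Chapter 4]{janson}. It is compact, and its eigenvalues are the numbers $\exp(-\sum_jm_jE_j)$.

By \eqref{low}, the limiting Gaussian vectors are nondegenerate. So the atoms of $\mathcal F_r$ have positive limiting probabilities and null boundaries. In the orthonormal basis of normalized indicators of atoms, the finite matrix $\pi_r\ck\pi_r$ therefore converges to the corresponding compression of $\ck_\infty$. As $r\to\infty$, these compressions converge to $\ck_\infty$ in norm, because $\ck_\infty$ is compact and the $\sigma$-algebras increase to the full one. Together with \eqref{unif} and the min-max principle, this shows that for every $i$, the $i$th eigenvalue of $\ck$ converges to the $i$th eigenvalue of $\ck_\infty$. Taking logarithms completes the proof.
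\end{proof}

\end{document}
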